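\documentclass[reqno,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,mathrsfs,mathtools,amsmath,amsthm,amssymb,bbm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}
\newcommand{\HH}{\mathbb H}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{{\rm X}}
\newcommand{\F}{{\sf F}}
\newcommand{\D}{{\sf D}}
\newcommand{\e}{{\sf e}}
\newcommand{\sfd}{{\sf d}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\1}{\mathbbm 1}
\renewcommand{\d}{{\rm d}}
\newcommand{\LIP}{{\rm LIP}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cN}{\mathcal N}
\newcommand{\bx}{\mathbf x}
\newcommand{\bw}{\mathbf w}
\newcommand{\bg}{\mathbf g}
\newcommand{\bk}{\mathbf k}
\newcommand{\bu}{\mathbf u}
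\newcommand{\bl}{\boldsymbol\ell}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Metric currents via Lipschitz derivations:\\ Jacobians and uniform convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any $k$ Lipschitz derivations on a metric measure space define a Jacobian determinant on $k$-tuples of Lipschitz functions. The resulting functional satisfies the axioms of an Ambrosio--Kirchheim current, with the possible exception of continuity. We determine the separable Banach spaces in which continuity is automatic: exterior products of derivations are metric currents, for every finite reference measure, if and only if the space has an equivalent $2$-uniformly convex norm. Thus the calculus of derivations extends to all degrees in Hilbert spaces and in $L^p$ for $1<p\le2$. It breaks down in degree two in $\ell^p$ for every $p>2$, even for divergence-free derivations.

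No doubling, Poincar\'e or finite-dimensionality hypothesis is needed. The main tool is a dimension-free inequality for Jacobians against singular measures, which we derive from a square-function estimate for cocycles of the free group. As an application, we characterise the $k$-vector measures on a Hilbert space that are metric currents.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{General overview}
\subsubsection{The classical Euclidean setting}
Let us say that $f^n\to f$ \textbf{in $\LIP$} if the functions $f^n$ are equi-Lipschitz and converge to $f$ pointwise. In $\R^d$, this convergence implies the weak$^*$ convergence of the partial derivatives, and also that of their minors:
\begin{equation}\label{eq:classical}
f^n_j\to f_j\text{ in }\LIP\quad\Longrightarrow\quad
\det(\partial_if^n_j)_{i,j\le k}\rightharpoonup\det(\partial_if_j)_{i,j\le k}\quad\text{weakly$^*$ in }L^\infty(\R^d).
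\end{equation}
This theorem of Morrey and Reshetnyak is the basis of the theory of polyconvex variational problems \cite{Ball}. Its proof has two ingredients: integration by parts and the symmetry of second derivatives. The first is available on every metric measure space. The second has no evident meaning there.

\subsubsection{Brief history of derivations and currents}
In degree one, the various calculi on metric measure spaces agree. Ambrosio, Ikonen, Lu\v ci\'c and Pasqualetto \cite{AILP1} completed the proof that Lipschitz approximation, derivations, plans and modulus lead to the same Sobolev space. In \cite{AILP2} they identified suitable classes of derivations, plans and normal $1$-currents. In degree $k\ge2$, there are three natural ways to define an oriented $k$-dimensional object of finite mass.
\begin{itemize}
\item The \textbf{F-approach} takes limits in mass of normal currents. In $\R^d$, it gives the Federer--Fleming flat chains of finite mass.
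\item The \textbf{M-approach}, due to Ambrosio and Kirchheim \cite{AK}, adopts \eqref{eq:classical} as an axiom. It gives the metric currents.
\item The \textbf{D-approach} starts from derivations $b_1,\dots,b_k$ in the sense of Weaver \cite{Wea} and considers their exterior product
\begin{equation}\label{eq:wedge}
(b_1\wedge\dots\wedge b_k)(h,f_1,\dots,f_k)\coloneqq\int h\det\big(b_i(f_j)\big)\,\d\mm .
\end{equation}
\end{itemize}
The equality \textbf F$=$\textbf M in $\R^d$ was the flat chain conjecture of \cite{AK}. It holds for $k=1$ by Schioppa \cite{Sch} and for $k=d$ by De Philippis and Rindler \cite{DPR}. Alberti, Bellettini, Marchese and Tak\'a\v c \cite{ABMT} have recently disproved it for all $2\le k<d$; see also \cite{Nuc} for a description of flat chains among metric currents.

This leaves the comparison between \textbf M and \textbf D. Under a finite-generation hypothesis, Schioppa \cite{Sch} represented every metric current by a $k$-vector of derivations. The converse is the difficult direction. The functional \eqref{eq:wedge} is continuous in each $f_j$ separately, but the axioms require joint continuity. Williams \cite{Wil} showed that joint continuity fails for the two horizontal vector fields of the Heisenberg group. In $\R^d$, Alberti, Bate and Marchese \cite{ABM} gave a necessary condition and a sufficient one, and left open whether they match.

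The Heisenberg group does not embed bi-Lipschitzly into any reflexive Banach space. It is therefore natural to ask which geometric property of the ambient space can take the place of the symmetry of second derivatives. We answer this question for Banach spaces.

\subsection{Contents of this work}
Our main result is the following. The terminology is recalled in Section \ref{sec:prel}.

\begin{theorem}\label{thm:main}
Let $\B$ be a separable Banach space. Then the following conditions are equivalent:
\begin{itemize}
\item[\rm i)] $\B$ admits an equivalent $2$-uniformly convex norm.
\item[\rm ii)] For every finite Borel measure $\mm$ on $\B$, every $k\ge1$ and all Weaver derivations $b_1,\dots,b_k$, the product $b_1\wedge\dots\wedge b_k$ is a metric current.
\item[\rm iii)] For every compactly supported finite Borel measure $\mm$ on $\B$ and all divergence-free Weaver derivations $b_1,b_2$, the product $b_1\wedge b_2$ is a metric current.
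\end{itemize}
\end{theorem}

Condition i) holds for Hilbert spaces, and for $L^p$ and the Schatten classes when $1<p\le2$ \cite{BCL}. It fails for $\ell^p$ when $p>2$, so uniform convexity alone is not enough. Conditions ii) and iii) involve only the bi-Lipschitz class of the distance. Hence the theorem is also a metric characterisation of i), of a different nature from the one by Markov convexity \cite{MN}. The implication i)$\Rightarrow$ii) is proved for every metric measure space that embeds piecewise into $2$-uniformly convex spaces (Theorem \ref{thm:positive}).

As a consequence, a $k$-vector measure on a separable Hilbert space is a metric current precisely when it is tangent to the bundle spanned by the derivations (Corollary \ref{cor:Hilbert}). In finite dimension this bears on the question of \cite{ABM}. We make no claim of priority for that special case: the contribution of this work is the dimension-free statement together with its converse.

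The exponent $2$ has a simple heuristic explanation. At the $n$-th scale, the flows of two derivations fail to commute by a relative amount $\beta_n$, and the test functions fail to be affine along the flows by a relative amount $\alpha_n$. The mean Jacobian then changes by about $\alpha_n\beta_n$. The sequence $(\alpha_n)_n$ lies in $\ell^2$ and in general in nothing smaller, so one needs $(\beta_n)_n\in\ell^2$. The main difficulty is that following the flows along straight coordinate lines gives no such estimate. We follow them along random self-similar paths instead.

\paragraph{Section \ref{sec:prel}.} We recall uniform convexity, derivations and currents, and we relate derivations on Banach spaces to vector fields.

\paragraph{Section \ref{sec:words}.} This is the core of the paper. We construct a random substitution on the free group along which every cocycle with values in a $2$-uniformly convex space is linear, up to square-summable errors. We deduce an inequality for the commutator of two orthogonal operators.

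\paragraph{Section \ref{sec:jac}.} Optimal transport turns the commutator inequality into an estimate for $2\times2$ Jacobians against almost invariant measures. A factorisation into shears gives Jacobians of every order.

\paragraph{Section \ref{sec:neg}.} When i) fails, we convert a martingale with large quadratic variation into two divergence-free derivations whose product is not a current.

\paragraph{Section \ref{sec:equiv}.} We prove Theorem \ref{thm:main} and the application to Hilbert spaces.

\section{Preliminaries}\label{sec:prel}
\subsection{General notation}
Banach spaces are real. As in \cite{AILP1}, a metric measure space $(\X,\sfd,\mm)$ is complete and separable, and $\mm$ is a Borel measure that is finite on bounded sets. We write $\LIP(\X)$ and $\LIP_b(\X)$ for the Lipschitz and the bounded Lipschitz functions. Random variables are defined on finite probability spaces, and $\|U\|_2\coloneqq(\E\|U\|^2)^{1/2}$.

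\subsection{Uniform convexity and martingales}
\begin{definition}
Let $c\in(0,1]$. A Banach space $E$ is \textbf{$c$-convex} if
\begin{equation}\label{eq:UC}
\|u+v\|^2+c\|u-v\|^2\le2\|u\|^2+2\|v\|^2\quad\text{for every }u,v\in E.
\end{equation}
It is \textbf{$2$-uniformly convex} if it is $c$-convex for some $c$.
\end{definition}
A space is $2$-uniformly convex if and only if its modulus of convexity is bounded below by a positive multiple of $t^2$, see \cite{BCL}. Property \eqref{eq:UC} passes to subspaces, quotients and $\ell^2$-sums, and Hilbert spaces have it for every $c$.

\begin{lemma}\label{lem:mart}
Let $E$ be $c$-convex and set $\theta\coloneqq\log_4(4-c)\in(0,1)$. Then every random vector $U$ and every martingale difference sequence $(D_l)_{l\le m}$ in $E$ satisfy
\begin{align}
\|\E U\|^2+\tfrac c2\|U-\E U\|_2^2&\le\|U\|_2^2,\label{eq:cotype}\\
\|D_1+\dots+D_m\|_2&\le2m^\theta\max_l\|D_l\|_2.\label{eq:type}
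\end{align}
\end{lemma}
\begin{proof}
For \eqref{eq:cotype}, apply \eqref{eq:UC} to $U$ and $\E U$, take expectations, and use $\|U+\E U\|_2\ge2\|\E U\|$. For \eqref{eq:type}, Jensen's inequality gives $\|D_1-D_2\|_2\ge\|D_1\|_2$. Hence $\|D_1+D_2\|_2^2\le(4-c)\max_{l\le2}\|D_l\|_2^2$. Iterating on consecutive blocks gives the constant $m^\theta$ when $m$ is a power of $2$. In general, add null differences.
\end{proof}

\subsection{Derivations and currents}
\begin{definition}
A \textbf{Weaver derivation} on $(\X,\sfd,\mm)$ is a linear map $b\colon\LIP_b(\X)\to L^\infty(\mm)$ that satisfies the Leibniz rule and a bound $|b(f)|\le C\,\Lip(f)$, and such that $b(f^n)\rightharpoonup b(f)$ weakly$^*$ whenever $f^n\to f$ in $\LIP$. The space of these maps is denoted by $\mathscr X(\mm)$. For finite $\mm$, we call $b$ \textbf{divergence-free} if $\int b(f)\,\d\mm=0$ for all $f\in\LIP_b(\X)$.
\end{definition}
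Weaver derivations are \textbf{strongly local}: $b(f)=b(g)$ holds $\mm$-a.e.\ on $\{f=g\}$. Consequently they extend to $\LIP(\X)$ with the same continuity property, and the Lipschitz constant in the bound may be computed locally. Every bounded element of the Lipschitz tangent module of \cite{AILP1} is a Weaver derivation. For these facts see \cite[Section 4.3]{AILP1}.

A \textbf{metric $k$-current} \cite{AK} is a multilinear functional $T(h,f_1,\dots,f_k)$ on $\LIP_b(\X)\times\LIP(\X)^k$ with three properties. It vanishes if some $f_j$ is constant near $\{h\ne0\}$. It is bounded by $\prod_j\Lip(f_j)\int|h|\,\d\mu$ for some finite measure $\mu$. It is continuous when all the $f_j$ converge in $\LIP$ simultaneously. For finite $\mm$, the functional \eqref{eq:wedge} always has the first two properties. It is therefore a metric current if and only if
\begin{equation}\label{eq:WC}
f^n_j\to f_j\text{ in $\LIP$ for all }j\quad\Longrightarrow\quad\det\big(b_i(f_j^n)\big)\rightharpoonup\det\big(b_i(f_j)\big)\quad\text{weakly$^*$ in }L^\infty(\mm).
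\end{equation}

Let $\B$ be a separable Banach space. A function $u$ on $\B$ is \textbf{cylindrical} if $u=U\circ{\sf q}$, where ${\sf q}\colon\B\to V$ is the projection onto a finite-dimensional quotient and $U\in C^1(V)$ is Lipschitz. With the quotient norm on $V$, we have $\Lip(u)=\Lip(U)$.

Every $f\in\LIP(\B)$ is a pointwise limit of cylindrical functions whose Lipschitz constants and supremum norms do not exceed those of $f$. Indeed, take a dense sequence $(y_a)_a$ and a finite set $\Lambda_n$ of unit functionals norming all differences $y_a-y_{a'}$ with $a,a'\le n$. The function
\[
y\mapsto\min_{a\le n}\Big(f(y_a)+\Lip(f)\max_{\lambda\in\Lambda_n}|\lambda(y-y_a)|\Big)
\]
agrees with $f$ at $y_1,\dots,y_n$, and it suffices to truncate and mollify it.

Given a finite Borel measure $\mm$ on $\B$, we call $v\in L^1(\mm;\B)$ a \textbf{tangent field} if $\d u^n(v)\rightharpoonup0$ weakly in $L^1(\mm)$ whenever the $u^n$ are cylindrical and $u^n\to0$ in $\LIP$.

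\begin{lemma}[Derivations and vector fields]\label{lem:fields}
Let $\mm$ be a finite Borel measure on a separable Banach space $\B$.
\begin{itemize}
\item[\rm i)] If $v$ is a bounded tangent field, there is a unique $b\in\mathscr X(\mm)$ with $b(u)=\d u(v)$ for all cylindrical $u$.
\item[\rm ii)] If $\mm$ has compact support and $\B$ is reflexive, every $b\in\mathscr X(\mm)$ arises in this way.
\item[\rm iii)] If $\mm$ has compact support, $v\in L^\infty(\mm;\B)$, and $\int\d u(v)\,\d\mm=0$ for all cylindrical $u$, then $v$ is tangent and $b$ is divergence-free.
\end{itemize}
\end{lemma}
\begin{proof}
i) Let $u^n\to f$ in $\LIP$ with $u^n$ cylindrical. Applying the definition to differences of subsequences shows that $\d u^n(v)$ has a weak$^*$ limit $b(f)$, independent of the sequence. The bound and the Leibniz rule pass to the limit. Pointwise convergence is metrisable on equi-Lipschitz sets and weak$^*$ convergence is metrisable on bounded subsets of $L^\infty(\mm)$, so a diagonal argument gives the continuity of $b$.

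ii) The restriction of $b$ to $\B^*$ is a bounded operator into $L^\infty(\mm)$. Since $\B^*$ is separable and $\B$ is reflexive, there is a bounded measurable $v$ with $b(\lambda)=\lambda(v)$ for all $\lambda\in\B^*$. By locality and the Leibniz rule, $b(u)=\d u(v)$ if $u$ agrees near the support of $\mm$ with a polynomial in finitely many functionals. Approximating $U$ locally in $C^1$ by polynomials gives the identity for every cylindrical $u$.

iii) For cylindrical $\varphi$ and $u^n\to0$ in $\LIP$, we have $\int\varphi\,\d u^n(v)\,\d\mm=-\int u^n\,\d\varphi(v)\,\d\mm\to0$. Such $\varphi$ are dense in $L^1(\mm)$, so $v$ is tangent. The last assertion follows by approximation.
\end{proof}

\subsection{Bibliographical notes}
\begin{itemize}
\item Lemma \ref{lem:mart} is an elementary form of Pisier's martingale inequalities \cite{Pis}.
\item Cylindrical functions are a standard tool in weighted Banach spaces, see \cite{AILP1} and the references therein.
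\end{itemize}

\subsection{List of symbols}
\begin{tabular}{p{2.4cm}p{11.4cm}}
$\theta$ & the exponent $\log_4(4-c)$; Lemma \ref{lem:mart}\\
$\mathscr X(\mm)$ & space of Weaver derivations\\
$b_1\wedge\dots\wedge b_k$ & exterior product of derivations; \eqref{eq:wedge}
\end{tabular}

\section{Random words and cocycles}\label{sec:words}
Let $\F$ be the free group on two generators $x_1,x_2$. If $\F$ acts by linear isometries on a Banach space $E$, a \textbf{cocycle} is a map $\Theta\colon\F\to E$ with $\Theta(ww')=\Theta(w)+w\Theta(w')$. We set $|\Theta|\coloneqq\max_i\|\Theta(x_i)\|$. In this section $c$ is fixed. Constants $C$ depend only on $c$ and on any objects shown as subscripts.

\subsection{Words and their realisations}
A \textbf{word} $\gamma$ is a finite string, not necessarily reduced, in the letters $x_1,x_2,x_1^*,x_2^*$. Its length is $|\gamma|$. The word $\gamma^*$ is obtained by reversing the order and exchanging $x_i$ with $x_i^*$. Reading $x_i$ and $x_i^*$ as the steps $e_i$ and $-e_i$, we get a lattice path from the origin. Its \textbf{endpoint} is denoted by $\e(\gamma)\in\Z^2$, and $\gamma$ is a \textbf{loop} if $\e(\gamma)=0$.

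Let $\cA$ be the algebra of finite real linear combinations of words. We use the two-sided ideals
\begin{align*}
\cI&\coloneqq\Big\{\sum t_\gamma\gamma\ \Big|\ \sum t_\gamma=0\Big\},&
\cI_2&\coloneqq\Big\{\sum t_\gamma\gamma\in\cI\ \Big|\ \sum t_\gamma\e(\gamma)=0\Big\},\\
\cK&\coloneqq{\rm span}\{\gamma-\gamma'\mid\e(\gamma)=\e(\gamma')\},&
\cR&\coloneqq{\rm span}\{\gamma(1-ss^*)\gamma'\mid s\text{ is a letter}\}.
\end{align*}
They are $*$-invariant and $\cR\subseteq\cK\subseteq\cI_2\subseteq\cI$. The quotients $\cA/\cR$ and $\cA/\cK$ are the group algebras of $\F$ and $\Z^2$. Writing $[\xi,\eta]\coloneqq\xi\eta-\eta\xi$, we have
\begin{equation}\label{eq:ideals}
\cK=\cA[x_1,x_2]\cA+\cR,\qquad\cI_2=\cI^2+\cR.
\end{equation}
The second identity holds because $\gamma-1\equiv\sum_i\e(\gamma)_i(x_i-1)$ modulo $\cI^2+\cR$.

Let $\bx_1,\bx_2$ be random elements of $\F$. A \textbf{realisation} $\bw_\gamma$ of a word $\gamma$ is obtained by replacing each letter $x_i$ with a copy of $\bx_i$, and each $x_i^*$ with a copy of $\bx_i^{-1}$, all copies being independent. If $\F$ acts on $E$, we let $\gamma$ act by $v\mapsto\E[\bw_\gamma v]$. By independence this is a representation of $\cA$, in which words act as contractions.

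\begin{definition}[Substitution]
A \textbf{substitution} of ratio $M\ge2$ is a pair of random words $\Gamma_1,\Gamma_2$ with $\e(\Gamma_i)=Me_i$. The \textbf{generators of level $n$} are defined recursively. We set $\bx_i^0\coloneqq x_i$. To obtain $\bx_i^{n+1}$, we draw $\Gamma_i$ and then realise it with $\bx_1^n,\bx_2^n$.
\end{definition}
We denote by $\bw^n_\gamma$ and $\xi^{(n)}$ the realisations and the operators of level $n$. The image of $\bw^n_\gamma$ in the abelianisation of $\F$ is $M^n\e(\gamma)$. Let $\sigma$ be the endomorphism of $\cA$ with $\sigma(x_i)=\E\Gamma_i$ and $\sigma(x_i^*)=\E\Gamma_i^*$. Then
\begin{equation}\label{eq:sigma}
\xi^{(n+1)}=(\sigma\xi)^{(n)}\quad\text{for every }\xi\in\cA.
\end{equation}

\begin{theorem}[Square-summable linearisation]\label{thm:lin}
There is a substitution, depending only on $c$, with the following property. Let $\Theta$ be a cocycle with values in a $c$-convex space $E$. Then there exist $a^n=(a^n_1,a^n_2)\in E^2$ and $\beta_n\ge0$ such that $\sum_{n\ge0}\beta_n^2\le C|\Theta|^2$ and
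\[
\big\|M^{-n}\Theta(\bw_\gamma^n)-\e(\gamma)\cdot a^n\big\|_2\le C_\gamma\beta_n\quad\text{for every word $\gamma$ and every }n\ge0.
\]
\end{theorem}

\subsection{Construction of the substitution}
Fix an integer $M\ge2$ such that $8(6M)^\theta\le M$. Let $p=(p_1,p_2)$ have independent coordinates with
\[
\PP(p_j=l)=(M-|l|)/M^2\quad\text{for }|l|<M.
\]
This is the law of the difference of two independent uniform variables on $\{0,\dots,M-1\}$. Since $l(M-l)+(l-M)l=0$, we have
\begin{equation}\label{eq:tent}
\E[\,p_j\mid p\bmod M\,]=0.
\end{equation}
Negative powers of $x_i$ will stand for powers of $x_i^*$. Define
\begin{gather*}
\tau_p\coloneqq x_1^{p_1}x_2^{p_2},\qquad\gamma_{i,p}\coloneqq\tau_px_i^M\tau_p^*,\qquad W_i\coloneqq\E\gamma_{i,p},\\
A_i\coloneqq\frac1M\sum_{l=0}^{M-1}x_i^l,\qquad Q_i\coloneqq\E[\tau_p]A_i.
\end{gather*}
Thus $\gamma_{i,p}$ is a randomly displaced segment, and $|\gamma_{i,p}|\le5M$.

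The \textbf{Fox derivatives} $\D_j\colon\cA\to\cA$ are the linear maps given on words by
\[
\D_j(s_1\cdots s_m)\coloneqq\sum_{l\,:\,s_l=x_j}s_1\cdots s_{l-1}-\sum_{l\,:\,s_l=x_j^*}s_1\cdots s_l.
\]
For words we have $\D_j(\gamma\gamma')=\D_j\gamma+\gamma\D_j\gamma'$. Modulo $\cR$, we also have $\D_j\gamma^*\equiv-\gamma^*\D_j\gamma$ and $\gamma-1\equiv\sum_j(\D_j\gamma)(x_j-1)$. Since $\D_j\tau_p-p_j\in\cI$ and $\E p_j=0$, the element $G_j\coloneqq\E\D_j\tau_p$ belongs to $\cI$.

\begin{lemma}\label{lem:alg}
For $i,j\in\{1,2\}$ there is a convex combination of words $Q_{ij}$ such that
\begin{align}
\D_jW_i-M\delta_{ij}Q_i&\in(W_1-1)\cI+(W_2-1)\cI+\cK\cI+\cR,\label{eq:alg1}\\
\D_jW_i-M\delta_{ij}Q_i+(W_i-1)G_j&\in\cK,\label{eq:alg2}\\
MQ_i(x_j-1)-(W_j-1)Q_{ij}&\in\cK.\label{eq:alg3}
\end{align}
\end{lemma}
\begin{proof}
Modulo $\cR$, we have
\begin{equation}\label{eq:fox}
\D_j\gamma_{i,p}\equiv(1-\gamma_{i,p})\D_j\tau_p+M\delta_{ij}\tau_pA_i.
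\end{equation}
Taking expectations, the left-hand side of \eqref{eq:alg2} is congruent to $\E[(W_i-\gamma_{i,p})\D_j\tau_p]$ modulo $\cR$. As $W_i-\gamma_{i,p}\in\cK$, this proves \eqref{eq:alg2}. Modulo $\cK\cI$, the same element is congruent to $-\kappa$, where $\kappa\coloneqq\E[p_j\gamma_{i,p}]\in\cI$.

Let $\mathcal J\coloneqq(W_1-1)\cA+(W_2-1)\cA+\cK$. Since $W_l\equiv x_l^M$ modulo $\cK$, this is the kernel of the natural homomorphism from $\cA$ to the group algebra of $(\Z/M\Z)^2$. We have $1-\gamma_{i,p}\in\mathcal J$, and \eqref{eq:tent} says that $\E[p_j\tau_p]\in\mathcal J$. Hence $\D_l\kappa\in\mathcal J$ for $l=1,2$ by \eqref{eq:fox}. Because $\kappa\equiv\sum_l(\D_l\kappa)(x_l-1)$ modulo $\cR$, we get $\kappa\in\mathcal J\cI+\cR$. Together with $G_j\in\cI$, this proves \eqref{eq:alg1}.

Finally, in the commutative algebra $\cA/\cK$ we have $Q_i=A_1A_1^*A_2A_2^*A_i$ and $MA_j(x_j-1)=W_j-1$. Removing one factor $A_j$ from the product gives $Q_{ij}$.
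\end{proof}

Expand the elements in Lemma \ref{lem:alg} once and for all. Write those of $\cK$ as combinations of differences $\gamma-\gamma'$ with equal endpoints, those of $\cK\cI$ as combinations of terms $(\gamma-\gamma')\iota$ with $\iota\in\cI$, and those of $\cR$ as combinations of terms $\gamma(1-ss^*)\gamma'$. Let $\Lambda$ be an integer larger than the length of every word that occurs. Let $\mathscr L$ be the set of non-empty loops of length at most $2\Lambda$.

Let $\ell$ be a random loop, independent of $p$, that is empty with probability $1-\eps$ and is otherwise uniformly distributed in $\mathscr L$. Put $L\coloneqq\E\ell\in\cA$. Our substitution is
\begin{equation}\label{eq:subst}
\Gamma_i\coloneqq\ell\,\gamma_{i,p},
\end{equation}
where $\eps\in(0,1/2)$ is so small that $\E|\Gamma_i|^2\le(6M)^2$. All these choices depend only on $c$.

\subsection{Proof of the linearisation theorem}
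\begin{proof}[Proof of Theorem \ref{thm:lin}]
For a random element $\bw$ of $\F$ and a random vector $U$ on the same probability space, define the possibly infinite seminorm
\[
[U]_\bw\coloneqq\inf\big\{\|\xi\|_2+\|\zeta\|_2\ \big|\ U=\xi+\bw\zeta,\ \E\xi=\E\zeta=0\big\}.
\]
We have $\|U\|_2\le[U]_\bw$, with equality if $\E U=0$, and $[\bw^{-1}U]_{\bw^{-1}}=[U]_\bw$.

\smallskip\noindent
\textbf{Step 1.} \emph{The inductive representation.} At each level $n$ we construct deterministic vectors $a_i,\chi_{ij},\psi\in E$ and random vectors $U_i$ such that
\begin{equation}\label{eq:state}
M^{-n}\Theta(\bx_i)=a_i+z_i+(\bx_i-1)\psi+U_i,\qquad z_i\coloneqq\sum_j(x_j-1)\chi_{ij}.
\end{equation}
Here and below the superscript $n$ is omitted, and realisations and operators are of level $n$. We track the quantities
\[
\omega_n\coloneqq\max_{i,j}\|(\bx_j-1)a_i\|_2,\quad\chi_n\coloneqq\max_{i,j}\|\chi_{ij}\|,\quad\psi_n\coloneqq\|\psi\|,\quad\rho_n\coloneqq\max_i[U_i]_{\bx_i}.
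\]
At level $0$ we take $a_i=\Theta(x_i)$, and the other vectors are zero. We will prove that
\begin{equation}\label{eq:rec}
\begin{split}
\textstyle\sum_i\|a_i^{n+1}\|^2&\le\textstyle\sum_i\|a_i^n\|^2-C^{-1}\omega_n^2,\\
\chi_{n+1}&\le\tfrac12\chi_n+C\omega_n,\\
\psi_{n+1}+\rho_{n+1}&\le\tfrac12(\psi_n+\rho_n)+C(\omega_n+\chi_n).
\end{split}
\end{equation}
Taken in order, these inequalities show that $\beta_n\coloneqq\omega_n+\chi_n+\psi_n+\rho_n$ satisfies $\sum_n\beta_n^2\le C|\Theta|^2$.

\smallskip\noindent
\textbf{Step 2.} \emph{Summation along a word.} Since $\Theta(w^{-1})=-w^{-1}\Theta(w)$, \eqref{eq:state} gives
\[
M^{-n}\Theta(\bx_i^{-1})=-\bx_i^{-1}(a_i+z_i)+(\bx_i^{-1}-1)\psi-\bx_i^{-1}U_i.
\]
Let $\bg_1\cdots\bg_m$ realise $\gamma=s_1\cdots s_m$, and put $\bw_l\coloneqq\bg_1\cdots\bg_l$. The cocycle identity yields
\begin{equation}\label{eq:word}
M^{-n}\Theta(\bw_m)=S_\gamma+(\bw_m-1)\psi+U_\gamma,
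\end{equation}
where $U_\gamma$ collects the contributions of the $U_i$, and
\[
S_\gamma\coloneqq\sum_i\Big(\sum_{l\,:\,s_l=x_i}\bw_{l-1}-\sum_{l\,:\,s_l=x_i^*}\bw_l\Big)(a_i+z_i).
\]
We have $\|(\bw_l-1)a_i\|_2\le l\omega_n$ and $\|z_i\|\le4\chi_n$. Therefore
\begin{equation}\label{eq:S}
\|S_\gamma-\e(\gamma)\cdot a\|_2\le C_\gamma(\omega_n+\chi_n),\qquad\E S_\gamma=\sum_j(\D_j\gamma)(a_j+z_j).
\end{equation}
For the same reason, $\|\iota a_i\|\le C_\iota\omega_n$ for every $\iota\in\cI$.

Given $\rho>\rho_n$, we can write $U_\gamma=\sum_l\bw_{l-1}(\xi_l+\bg_l\zeta_l)$. Here the triples $(\bg_l,\xi_l,\zeta_l)$ are independent, and $\xi_l,\zeta_l$ are centred with $\|\xi_l\|_2,\|\zeta_l\|_2\le\rho$. Thus
\[
U_\gamma=\sum_l\bw_{l-1}\xi_l+\bw_m\sum_l(\bg_{l+1}\cdots\bg_m)^{-1}\zeta_l.
\]
The first sum is a sum of martingale differences, and so is the second when read backwards. By \eqref{eq:type}, both are centred with $\|\cdot\|_2$-norm at most $2m^\theta\rho$. In particular $\|U_\gamma\|_2\le C_\gamma\rho_n$. By \eqref{eq:word} and \eqref{eq:S}, the theorem therefore follows from \eqref{eq:rec}.

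From now on fix $i$, and let $\bw=\bl\,\mathbf v$ be a realisation of $\Gamma_i=\ell\gamma_{i,p}$, so that $\bw=\bx_i^{n+1}$. Applying the preceding bounds conditionally on $\Gamma_i$, we obtain
\begin{equation}\label{eq:contract}
[U_{\Gamma_i}]_\bw\le4\big(\E|\Gamma_i|^{2\theta}\big)^{1/2}\rho_n\le4(6M)^\theta\rho_n\le\tfrac M2\rho_n.
\end{equation}

\smallskip\noindent
\textbf{Step 3.} \emph{Terms absorbed by the random loop.} Write $U\approx U'$ if $[U-U']_\bw\le C(\omega_n+\chi_n)$. We claim that
\begin{equation}\label{eq:absorb}
\big[\E[(\bk-1)Y]\big]_\bw\le C\|Y\|_2
\end{equation}
whenever $\bk$ realises a loop $k\in\mathscr L$ and $Y$ is any random vector defined jointly with $\bk$. By conditioning, we may assume that $Y=Y(\bk)$. The vector
\[
\zeta'\coloneqq\frac{\1_{\{\ell=k\}}}{\PP(\ell=k)}Y(\bl)-\frac{\1_{\{\ell\text{ is empty}\}}}{1-\eps}\E Y
\]
is centred and satisfies $\E[\bl\zeta']=\E[(\bk-1)Y]\eqqcolon y$. By independence, $\zeta\coloneqq\mathbf v^{-1}\zeta'$ is centred too, and $\E[\bw\zeta]=y$. The decomposition $y=(y-\bw\zeta)+\bw\zeta$ proves \eqref{eq:absorb}.

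Next let $\bu,\bu'$ be possibly dependent realisations of two words of length at most $\Lambda$ with the same endpoint. Let $\bu''$ be a copy of $\bu$ independent of everything else. Since $\bu-\bu'=(\bu\bu''^{-1}-1)\bu''-(\bu'\bu''^{-1}-1)\bu''$, estimate \eqref{eq:absorb} gives
\begin{equation}\label{eq:absorb2}
\big[\E[(\bu-\bu')Y]\big]_\bw\le C\|Y\|_2.
\end{equation}
We draw four consequences.
\begin{itemize}
\item[a)] If $y\in E$ and $\|y\|\le C(\omega_n+\chi_n)$, then $Ly\approx y$. This follows from \eqref{eq:absorb}.
\item[b)] The elements of $\cK$ in \eqref{eq:alg2} and \eqref{eq:alg3}, applied to $z_j$ and $\chi_{ij}$, give vectors $\approx0$. So does the element of $\cK\cI$ in \eqref{eq:alg1}, applied to $a_j$. This follows from \eqref{eq:absorb2}.
\item[c)] The element of $\cR$ in \eqref{eq:alg1}, applied to $a_j$, gives a vector $\approx0$. Indeed, let $\bu,\bg,\bg'$ be independent realisations of $\gamma,s,s$. Then
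\[
\gamma(1-ss^*)\gamma'a_j=\E[(\bu\bg-\bu\bg')Y],\qquad Y\coloneqq\bg^{-1}(\gamma'a_j)-a_j.
\]
Since $\|Y\|_2\le C\omega_n$, we can apply \eqref{eq:absorb2}.
\item[d)] $\E S_\ell\approx0$. Indeed, if $\bk$ realises $k\in\mathscr L$, then $\bk^{-1}$ realises $k^*$ and $S_{k^*}=-\bk^{-1}S_k$. Hence $\E S_k+\E S_{k^*}=-\E[(\bk^{-1}-1)S_k]$. This is $\approx0$ by \eqref{eq:absorb} and \eqref{eq:S}, because $\e(k)=0$. It remains to note that $\ell$ and $\ell^*$ have the same law.
\end{itemize}

\smallskip\noindent
\textbf{Step 4.} \emph{Passage to the next level.} By \eqref{eq:S}, we have
\[
S_{\Gamma_i}\approx\E S_{\Gamma_i}=\E S_\ell+L(MQ_ia_i+y_i),\qquad y_i\coloneqq\sum_j(\D_jW_i)(a_j+z_j)-MQ_ia_i,
\]
and $\|y_i\|\le C(\omega_n+\chi_n)$. In $y_i$, apply \eqref{eq:alg1} to the $a_j$, then \eqref{eq:alg2} to the $z_j$, and finally \eqref{eq:alg3} to the resulting term $MQ_iz_i$. By b) and c),
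\[
y_i\approx\sum_j(W_j-1)(Q_{ij}\chi_{ij}+\eta_{ij})+(W_i-1)\psi',\qquad\psi'\coloneqq-\sum_jG_jz_j,
\]
for some vectors with $\|\eta_{ij}\|\le C\omega_n$. Note that $\psi'$ does not depend on $i$ and that $\|\psi'\|\le C\chi_n$.

By a), we may replace $Ly_i$ with $y_i$, and each $W_j$ in the last display with $LW_j$. The operator $LW_j$ is the action of $x_j$ at level $n+1$. Moreover $(\bw-LW_i)\psi'$ is centred, so it is $\approx0$. Using d), we conclude that
\[
S_{\Gamma_i}\approx MLQ_ia_i+\sum_j(LW_j-1)(Q_{ij}\chi_{ij}+\eta_{ij})+(\bw-1)\psi'.
\]
Insert this in \eqref{eq:word} and divide by $M$. We obtain \eqref{eq:state} at level $n+1$ with
\[
a_i^{n+1}\coloneqq LQ_ia_i,\qquad\chi^{n+1}_{ij}\coloneqq\frac{Q_{ij}\chi_{ij}+\eta_{ij}}M,\qquad\psi^{n+1}\coloneqq\frac{\psi+\psi'}M.
\]
The last two lines of \eqref{eq:rec} follow from \eqref{eq:contract} and the fact that $Q_{ij}$ is a contraction.

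For the first line, $Q_i$ is the mean of a random word that equals each of $1,x_1,x_2$ with positive probability. A realisation $\bu$ of this word therefore satisfies
\[
\max_j\|(\bx_j-1)a_i\|_2\le C\|\bu a_i-Q_ia_i\|_2.
\]
Now apply \eqref{eq:cotype} to $\bu a_i$ and use that $L$ is a contraction.
\end{proof}

\subsection{A commutator inequality}
\begin{theorem}\label{thm:comm}
Let $\Theta$ be a cocycle with values in a $c$-convex space, and let $\F$ also act orthogonally on a Hilbert space $H$. Suppose that $f,g\in H$ satisfy
\begin{equation}\label{eq:dom}
\|kf-f\|\le\|\Theta(k)\|\quad\text{and}\quad\|kg-g\|\le\|\Theta(k)\|
\end{equation}
for every $k$ in the commutator subgroup of $\F$. Then
\[
\big|\langle f,(x_1x_2-x_2x_1)g\rangle\big|\le C|\Theta|\max_i\big(\|x_if-f\|+\|x_ig-g\|\big).
\]
\end{theorem}
\begin{proof}
Let $(\beta_n)_n$ be given by Theorem \ref{thm:lin} for $\Theta$. Let $(\alpha_n)_n$ be the sum of the sequences given for the cocycles $w\mapsto wf-f$ and $w\mapsto wg-g$. By the Cauchy--Schwarz inequality, it suffices to bound the left-hand side by $C\sum_n\alpha_n\beta_n$. Define the functionals and the two-sided ideal
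\[
\lambda_n(\xi)\coloneqq\langle f,\xi^{(n)}g\rangle,\qquad\cN\coloneqq\cI_2\cK+\cK\cI_2+\cR.
\]

\noindent
\textbf{Step 1.} We claim that
\begin{equation}\label{eq:N}
|\lambda_n(\xi)|\le C_\xi M^{2n}\alpha_n\beta_n\quad\text{for every }\xi\in\cN.
\end{equation}
Let $\bu,\bu'$ be independent realisations of level $n$ of two fixed words $\gamma,\gamma'$ with the same endpoint. Then $\bu'^{-1}\bu$ realises a loop. By \eqref{eq:dom} and Theorem \ref{thm:lin},
\begin{equation}\label{eq:hol}
\|\bu f-\bu'f\|_2\le C_{\gamma,\gamma'}M^n\min\{\alpha_n,\beta_n\}.
\end{equation}
Thus $\|\kappa^{(n)}f\|\le C_\kappa M^n\beta_n$ for $\kappa\in\cK$. Theorem \ref{thm:lin} also gives $\|\eta^{(n)}f\|\le C_\eta M^n\alpha_n$ for $\eta\in\cI_2$. The same bounds hold for $g$. Since $(\xi^*)^{(n)}$ is the adjoint of $\xi^{(n)}$, this proves \eqref{eq:N} on $\cI_2\cK+\cK\cI_2$.

For a generator of $\cR$, let $\bg$ realise $s^*$ at level $n$. Then
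\[
\lambda_n\big(\gamma(1-ss^*)\gamma'\big)=\E\big\langle(\bg-\E\bg)(\gamma^*)^{(n)}f,\ (\bg-\E\bg)(\gamma')^{(n)}g\big\rangle.
\]
By Jensen's inequality, the two factors are controlled by \eqref{eq:hol} for the words $s^*\gamma^*$ and $s^*\gamma'$. This proves \eqref{eq:N}.

\smallskip\noindent
\textbf{Step 2.} We claim that
\begin{equation}\label{eq:cubic}
(\sigma-M^4)(\sigma-M^3)(\sigma-M^2)[x_1,x_2]\in\cN.
\end{equation}
Since $\sigma$ multiplies endpoints by $M$, it preserves $\cI$, $\cI_2$ and $\cK$, and $(\sigma-M)\cI\subseteq\cI_2$. If $\Gamma$ is the random word substituted for a letter $s$, then
\[
\sigma(1-ss^*)=\E[1-\Gamma\Gamma^*]+\E[(\Gamma-\E\Gamma)(\Gamma-\E\Gamma)^*]\in\cR+\cK\cK\subseteq\cN.
\]
Hence $\sigma$ preserves $\cN$, and also the ideals
\[
\cK_1\coloneqq\cI\cK+\cK\cI+\cN,\qquad\cK_2\coloneqq\cI\cK\cI+\cN.
\]
By \eqref{eq:ideals}, we have $\cK=\R[x_1,x_2]+\cK_1$, where $\R[x_1,x_2]$ is the line spanned by the commutator, and $\sigma x_i\in1+M(x_i-1)+\cI^2+\cR$. The identity $[\xi,\iota\iota']=[\xi,\iota]\iota'+\iota[\xi,\iota']$ shows that $[\cA,\cI^2]\subseteq\cK_1$. It follows that $(\sigma-M^2)\cK\subseteq\cK_1$.

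For $\iota,\iota'\in\cI$ and $\kappa\in\cK$, we then get
\begin{align*}
\sigma(\iota\kappa)&\in(M\iota+\cI_2)(M^2\kappa+\cK_1)\subseteq M^3\iota\kappa+\cK_2,\\
\sigma(\iota\kappa\iota')&\in(M\iota+\cI_2)(M^2\kappa+\cK_1)(M\iota'+\cI_2)\subseteq M^4\iota\kappa\iota'+\cN,
\end{align*}
and similarly for $\kappa\iota$. Thus $(\sigma-M^3)\cK_1\subseteq\cK_2$ and $(\sigma-M^4)\cK_2\subseteq\cN$, which gives \eqref{eq:cubic}.

\smallskip\noindent
\textbf{Step 3.} Put $J_n\coloneqq M^{-2n}\lambda_n([x_1,x_2])$. Since $|J_n|\le2M^{-2n}\|f\|\|g\|$, we have $J\in\ell^1$. Let ${\sf S}$ be the shift $({\sf S}J)_n=J_{n+1}$. By \eqref{eq:sigma}, \eqref{eq:N} and \eqref{eq:cubic},
\[
\big\|({\sf S}-M^2)({\sf S}-M)({\sf S}-1)J\big\|_{\ell^1}\le C\sum_n\alpha_n\beta_n.
\]
For $t\ge2$ and $y\in\ell^1$, we have $\|({\sf S}-t)y\|_{\ell^1}\ge\|y\|_{\ell^1}$. Therefore
\[
|J_0|\le\|({\sf S}-1)J\|_{\ell^1}\le C\sum_n\alpha_n\beta_n.\qedhere
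\]
\end{proof}

\subsection{Bibliographical notes}
\begin{itemize}
\item The closest precedents of Theorem \ref{thm:lin} that we know are the estimates of Austin, Naor and Tessera \cite{ANT} and of Lafforgue and Naor \cite{LN}. They control commutators for maps from the Heisenberg group to uniformly convex spaces, and they use the relations of that group. Here there are no relations, and the random paths compensate for their absence.
\item The derivatives $\D_j$ are due to Fox \cite{Fox}. Property \eqref{eq:tent} is a Strang--Fix condition \cite{SF}.
\item The seminorm $[\,\cdot\,]_\bw$ is modelled on the forward--backward martingale decomposition of Lyons and Zheng, as used in \cite{NPSS}.
\end{itemize}

\subsection{List of symbols}
\begin{tabular}{p{2.4cm}p{11.4cm}}
$\e(\gamma)$, $\gamma^*$ & endpoint and reversal of a word\\
$\cI,\cI_2,\cK,\cR$ & ideals of the algebra of words $\cA$\\
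$\bw_\gamma^n$, $\xi^{(n)}$ & realisation and averaging operator of level $n$\\
$\Gamma_i$, $\sigma$ & the substitution and its mean; \eqref{eq:subst}, \eqref{eq:sigma}\\
$\D_j$ & Fox derivative
\end{tabular}

\section{A dimension-free inequality for Jacobians}\label{sec:jac}
Let $V$ be a finite-dimensional $c$-convex space and let $v_1,\dots,v_k\in V$ have norm at most $1$. We write $\partial_i$ for the derivative in the direction $v_i$. For $r>0$ and a finite, compactly supported measure $\nu\ge0$ on $V$, define
\[
\mathcal F_r\coloneqq\{u\in C^1(V)\mid\Lip(u)\le1,\ |u|\le r\},\qquad
\delta_r(\nu)\coloneqq\max_i\sup_{u\in\mathcal F_r}\Big|\int\partial_iu\,\d\nu\Big|.
\]
We call $\delta_r(\nu)$ the \textbf{invariance defect} of $\nu$. Note that $\delta_r(\nu)\le\nu(V)$.

\begin{theorem}\label{thm:jac}
There is a constant $C$, depending only on $c$ and $k$, such that for every compactly supported probability measure $\nu$ on $V$ we have
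\[
\Big|\int\det(\partial_iu_j)\,\d\nu\Big|\le C\,\delta_r(\nu)^{2^{1-k}}\quad\text{for all }u_1,\dots,u_k\in\mathcal F_r.
\]
\end{theorem}

\subsection{The case of two directions}
\begin{proof}[Proof of Theorem \ref{thm:jac} for $k=2$]
Let $f,g\in\mathcal F_r$ and $0<t<\min\{r,1/2\}$. Put $\delta\coloneqq\delta_r(\nu)+2t\le2$.

\smallskip\noindent
\textbf{Step 1.} \emph{Two permutations.} Since $\mathcal F_r$ is translation invariant, we have
\[
\int u(z+tv_i)-u(z)\,\d\nu(z)\le t\,\delta_r(\nu)\quad\text{for every }u\in\mathcal F_r.
\]
Let $\sfd_r(z,z')\coloneqq\min\{\|z-z'\|,r\}$. Up to an additive constant, every function that is $1$-Lipschitz for $\sfd_r$ is a uniform limit of elements of $\mathcal F_r$. By Kantorovich--Rubinstein duality, the $\sfd_r$-transport distance between $\nu$ and its translate by $tv_i$ is at most $t\delta_r(\nu)$.

Choose points $z(1),\dots,z(N)$ in the support of $\nu$ whose empirical measure is within transport distance $t^2$ of $\nu$. By Birkhoff's theorem on doubly stochastic matrices, there are permutations $\pi_1,\pi_2$ of $\Omega_0\coloneqq\{1,\dots,N\}$ with
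\begin{equation}\label{eq:cost}
\sum_{\omega\in\Omega_0}\sfd_r\big(z(\omega)+tv_i,z(\pi_i\omega)\big)\le Nt\delta.
\end{equation}
Draw an arc of colour $i$ from $\omega$ to $\pi_i\omega$. Its \textbf{cost} $d$ is the corresponding summand in \eqref{eq:cost}.

\smallskip\noindent
\textbf{Step 2.} \emph{Subdivision of the expensive arcs.} We enlarge $\Omega_0$ to a vertex set $\Omega$. Each vertex gets a position $z\in V$ and a height $h\in[0,1]$, which is zero unless stated otherwise.
\begin{itemize}
\item An arc with $d\le t$ is called \textbf{good} and is left unchanged.
\item An arc with $t<d<r$ is replaced by a chain of $\lceil d/t\rceil$ arcs of the same colour. The new positions are equally spaced on the segment between the endpoints.
\item An arc with $d=r$ is called \textbf{long}. It is replaced by three consecutive chains of $m\coloneqq\lceil r/t\rceil$ arcs of the same colour. Along the first, $z$ stays at the initial position and $h$ rises linearly to $1$. Along the \textbf{middle chain}, $h=1$. Along the third, $z$ stays at the final position and $h$ falls linearly to $0$. The positions inside the middle chain are arbitrary.
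\end{itemize}
At each new vertex, add an arc of the other colour from the vertex to itself. By \eqref{eq:cost}, there are at most $CN\delta$ new vertices and at most $CN\delta$ arcs that are not good.

Every vertex now has one incoming and one outgoing arc of each colour. So $\F$ acts on $\Omega$ on the right, and on functions by $(w\varphi)(\omega)\coloneqq\varphi(\omega w)$. We give each vertex the mass $1/N$ and put
\[
\tilde f\coloneqq(1-h)f(z),\qquad\tilde g\coloneqq(1-h)g(z).
\]
These elements of $L^2(\Omega)$ change by at most $2t$ along each arc.

\smallskip\noindent
\textbf{Step 3.} \emph{The cocycle.} Let $H'$ be a Euclidean space with an orthonormal basis $(\epsilon_\lambda)_\lambda$ indexed by the long arcs. The $\ell^2$-sum $V'\coloneqq V\oplus\R\oplus H'$ is $c$-convex. To an arc of colour $i$ from $\omega$ to $\omega'$ we assign the vector
\[
\begin{cases}
(-tv_i,\ 0,\ t\epsilon_\lambda)&\text{if it lies in the middle chain of }\lambda,\\
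\big(z(\omega')-z(\omega)-tv_i,\ r(h(\omega')-h(\omega)),\ 0\big)&\text{otherwise.}
\end{cases}
\]
Let $\Theta(w)(\omega)$ be the signed sum of these vectors along the path spelled by $w$ from $\omega$. Then $\Theta$ is a cocycle with values in the $c$-convex space $L^2(\Omega;V')$. The vector of a good arc has squared norm $d^2\le td$, and every other vector has norm at most $Ct$. Hence
\[
|\Theta|\le Ct\sqrt\delta.
\]

Let $k$ be in the commutator subgroup, let $\omega'=\omega k$, and write $\Theta(k)(\omega)=(B_1,B_2,B_3)$. We claim that
\begin{equation}\label{eq:dom2}
|\tilde f(\omega')-\tilde f(\omega)|\le\|B_1\|+|B_2|+2\|B_3\|.
\end{equation}
We always have $B_2=r(h(\omega')-h(\omega))$. Since $|f|\le r$, this settles the case in which $h(\omega)=1$ or $h(\omega')=1$. Otherwise the path begins and ends outside the middle chains. The $\lambda$-th coordinate of $B_3$ is then $mt$ times the net number of traversals of the middle chain of $\lambda$. If $B_3\ne0$, then $\|B_3\|\ge r$ and \eqref{eq:dom2} is trivial. If $B_3=0$, every arc of a middle chain is crossed equally often in the two directions. The terms $tv_i$ cancel because $k$ has trivial image in $\Z^2$. Hence $B_1=z(\omega')-z(\omega)$, and \eqref{eq:dom2} follows again.

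The same estimate holds for $\tilde g$. Thus \eqref{eq:dom} holds for the cocycle $3\Theta$, and Theorem \ref{thm:comm} gives
\begin{equation}\label{eq:disc}
\big|\langle(x_1^{-1}-1)\tilde f,(x_2-1)\tilde g\rangle-\langle(x_2^{-1}-1)\tilde f,(x_1-1)\tilde g\rangle\big|\le Ct^2\sqrt\delta.
\end{equation}

\smallskip\noindent
\textbf{Step 4.} \emph{Conclusion.} Suppose that all four arcs at $\omega\in\Omega_0$ are good. Then
\[
(x_i^{\pm1}-1)\tilde f(\omega)=\pm t\,\partial_if(z(\omega))+O(d)+o(t),
\]
where $d$ is the cost of the relevant arc. The term $o(t)$ is uniform, because $f$ is $C^1$ and $\nu$ has compact support. The same holds for $\tilde g$. The remaining vertices have total mass at most $C\delta$. By \eqref{eq:cost}, the expression inside the modulus in \eqref{eq:disc} equals
\[
-t^2\int\partial_1f\,\partial_2g-\partial_2f\,\partial_1g\,\d\nu+O(t^2\delta)+o(t^2),
\]
with a universal constant in $O(t^2\delta)$. Divide by $t^2$ and let $t\to0$.
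\end{proof}

\subsection{The general case}
\begin{proof}[Proof of Theorem \ref{thm:jac} for every $k$]
Let $\eps\coloneqq1/(2k)$. For $0\le m\le k$, put
\[
\Psi_m(z)\coloneqq z+\eps\sum_{l\le m}u_l(z)v_l.
\]
This is a $C^1$ diffeomorphism of $V$ with $2$-Lipschitz inverse. For $m\ge1$, set $h_m\coloneqq u_m\circ\Psi_{m-1}^{-1}\in2\mathcal F_r$ and $\Phi_m(z)\coloneqq z+\eps h_m(z)v_m$. Then $\Psi_m=\Phi_m\circ\Psi_{m-1}$ and $\det D\Phi_m=1+\eps\partial_mh_m\in[0,2]$. Define the non-negative measures $\nu_0\coloneqq\nu$ and
\[
\nu_m\coloneqq(\Psi_m)_\#\big(\det D\Psi_m\,\nu\big)=(\Phi_m)_\#\big((1+\eps\partial_mh_m)\nu_{m-1}\big).
\]
Their masses are at most $2^k$, and
\begin{equation}\label{eq:mass}
|\nu_m(V)-\nu_{m-1}(V)|\le\delta_r(\nu_{m-1}).
\end{equation}

Given $u\in\mathcal F_r$, let $U\coloneqq u\circ\Phi_m\in2\mathcal F_r$. The chain rule gives
\[
(1+\eps\partial_mh_m)\,(\partial_iu)\circ\Phi_m=\partial_iU+\eps\big(\partial_mh_m\,\partial_iU-\partial_ih_m\,\partial_mU\big).
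\]
Integrate against $\nu_{m-1}$, and apply the case of two directions to the normalisation of this measure. We obtain $\delta_r(\nu_m)\le C\delta_r(\nu_{m-1})^{1/2}$. Summing \eqref{eq:mass} over $m$, we find
\[
\Big|\int\det(\delta_{il}+\eps\partial_iu_l)\,\d\nu-1\Big|=|\nu_k(V)-1|\le C\,\delta_r(\nu)^{2^{1-k}}.
\]
For $S\subseteq\{1,\dots,k\}$, let $J_S$ be the determinant above with $u_l$ replaced by $0$ for $l\notin S$. Each $J_S$ satisfies the same estimate. Since
\[
\eps^k\det(\partial_iu_l)=\sum_S(-1)^{k-|S|}(J_S-1),
\]
the proof is complete.
\end{proof}

\subsection{Bibliographical notes}
\begin{itemize}
\item Finite-dimensional results on measures that are almost invariant in several directions include \cite{AM,DPR,DEB}. They are not used here.
\item The passage from two directions to $k$ adapts the classical factorisation of a diffeomorphism into maps that move one coordinate at a time.
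\end{itemize}

\subsection{List of symbols}
\begin{tabular}{p{2.4cm}p{11.4cm}}
$\mathcal F_r$ & $1$-Lipschitz functions of class $C^1$ bounded by $r$\\
$\delta_r(\nu)$ & invariance defect of a measure $\nu$
\end{tabular}

\section{Spaces that are not 2-uniformly convex}\label{sec:neg}
The goal of this section is the following result.

\begin{theorem}\label{thm:negative}
Let $\B$ be a separable Banach space with no equivalent $2$-uniformly convex norm. Then there exist a compactly supported finite measure $\mm$, divergence-free derivations $b_1,b_2\in\mathscr X(\mm)$, a compact set $K$, and equi-Lipschitz functions $f^n,g^n$ converging uniformly to $0$, such that
\[
\int_Kb_1(f^n)b_2(g^n)-b_2(f^n)b_1(g^n)\,\d\mm\ge\frac14\quad\text{for every }n.
\]
\end{theorem}

The statement is invariant under renorming, and $\B$ is infinite-dimensional. We may therefore assume that $\B=\R^2\oplus Z$ with the norm $\|(t_1,t_2,z)\|=|t_1|+|t_2|+\|z\|$. The space $Z$ has no equivalent $2$-uniformly convex norm either.

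\subsection{Martingales with large quadratic variation}
Let $r_1,r_2,\dots$ be independent fair signs. A \textbf{dyadic martingale} has the form $s_j=s_{j-1}+r_jd_j$, where $d_j$ depends only on $r_1,\dots,r_{j-1}$. Its \textbf{quadratic variation} is $\Sigma\coloneqq\sum_j\|d_j\|^2$.

\begin{lemma}\label{lem:block}
For every $\eps>0$ there is a finite dyadic martingale in $Z$ with $s_0=0$, $\|s_j\|\le\eps$, $d_j\ne0$ and $\PP(\Sigma>1)>1/2$.
\end{lemma}
\begin{proof}
The condition $d_j\neq0$ can be arranged by a small perturbation of a martingale chosen for $\eps/2$, so we ignore it. Suppose that the statement fails for some $\eps$. Let $D$ be the unit ball of $Z$ and $A\coloneqq4/\eps^2$. By translation and scaling, $\PP(\Sigma>A)\le1/2$ for every finite dyadic martingale with values in $D$. Restarting when the quadratic variation first exceeds $A$, we get $\PP(\Sigma>l(A+1))\le2^{-l}$. Hence $\E\Sigma\le2(A+1)$.

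For $z\in D$, let $\varphi(z)$ be the supremum of $\E\Sigma$ over these martingales starting at $z$. The function $\psi\coloneqq\varphi(0)-\varphi$ is bounded and even. By concatenation,
\[
\psi(z)+\|d\|^2\le\tfrac12\big(\psi(z+d)+\psi(z-d)\big)\quad\text{whenever }z\pm d\in D.
\]
Thus $\psi(z)\ge\|z\|^2$, and $\psi$ is convex and Lipschitz on $\frac34D$. Consequently $D'\coloneqq\{\psi\le1/4\}\subseteq\frac12D$ is the unit ball of an equivalent norm.

For $z,z'\in D'$, we have $\psi(\frac{z+z'}2)\le\frac14-\frac14\|z-z'\|^2$. The Lipschitz bound then gives a constant $\kappa>0$ such that $(1+\kappa\|z-z'\|^2)\frac{z+z'}2\in D'$. So the new norm is $2$-uniformly convex, a contradiction.
\end{proof}

We concatenate the martingales given by Lemma \ref{lem:block} for $\eps=2^{-n}$, $n\ge1$, using fresh signs in each block. The $n$-th block occupies the indices $N_{n-1}<j\le N_n$, where $N_0=0$. The resulting martingale $(s_j)_{j\geq0}$ converges uniformly and satisfies $\|s_j\|\le1$ and $0<\|d_j\|\le1$.

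\subsection{Splitting of sheets}
A \textbf{sheet} of slope $s\in Z$ is a set
\[
P=\{(t_1,t_2,z+t_2s)\mid(t_1,t_2)\in I\times J\},
\]
where $z\in Z$ and $I,J$ are compact intervals of positive length. Let $\lambda_P$ be its uniform probability measure, and put $X_1\coloneqq(1,0,0)$ and $X_2\coloneqq(0,1,s)$. For cylindrical $u$, define
\[
{\sf L}^i_P(u)\coloneqq\int\d u(X_i)\,\d\lambda_P.
\]
By the fundamental theorem of calculus, ${\sf L}^i_P$ is a signed measure of total mass zero on two opposite sides of $P$. We use the norm $\|{\sf L}\|_*\coloneqq\sup\{|{\sf L}(u)|\mid\Lip(u)\le1\}$. In this norm, ${\sf L}^i_P$ is bounded by $\|X_i\|$ and depends continuously on $z$ and on the endpoints of $I$ and $J$.

\begin{lemma}\label{lem:split}
Let $P$ be a sheet of slope $s$, let $d\in Z\setminus\{0\}$ and let $\eta>0$. Then there exist finitely many disjoint sheets $P'$, with signs $r_{P'}$ and weights $w_{P'}>0$, and a $1$-Lipschitz function $\vartheta_P\colon I\to[0,\eta]$ such that:
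\begin{itemize}
\item[\rm a)] $P'\subseteq P+[0,\eta]d$, the slope of $P'$ is $s+r_{P'}d$, and $\vartheta_P'=r_{P'}$ on the $t_1$-range of $P'$;
\item[\rm b)] the weights of the sheets of each sign add up to $1/2$;
\item[\rm c)] $\|\sum_{P'}w_{P'}{\sf L}^i_{P'}-{\sf L}^i_P\|_*\le\eta$ for $i=1,2$.
\end{itemize}
\end{lemma}
\begin{proof}
We make four modifications, each changing the two functionals by at most $\eta/4$.

First, replace $\lambda_P$ with $\tilde\lambda\coloneqq\frac1H\int_0^H\lambda_{P+hd}\,\d h$, where $H\le\eta$ is small.

Second, divide $I$ into $2m$ equal intervals. Let $r(t_1)$ take the values $+1$ and $-1$ on them alternately, starting with $+1$. Let $\vartheta_P$ be the primitive of $r$ that vanishes at the left endpoint. Replace $X_2$ with $X_2+r(t_1)d$. This changes the second functional by
\[
\int r(t_1)\,\d u(d)\,\d\tilde\lambda=\frac1H\int r(t_1)\big(u(y+Hd)-u(y)\big)\,\d\lambda_P(y).
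\]
By pairing adjacent intervals, the modulus of this quantity is at most $\Lip(u)|I|/(mH)$. For large $m$ the change is small enough, and $\vartheta_P\le\eta$.

Third, over each of the $2m$ intervals, slice the solid $P+[0,H]d$ by the planes $h=a+rt_2$, where $a\in\R$. The non-degenerate slices are disjoint sheets of slope $s+rd$. By Fubini's theorem, $\tilde\lambda$ is a mixture of their uniform measures, and each interval carries the mass $1/(2m)$. By continuity, we can replace each mixture by a finite one of the same mass.

Fourth, shrink the $2m$ intervals slightly, so that all the sheets are disjoint.
\end{proof}

\subsection{The counterexample}
\begin{proof}[Proof of Theorem \ref{thm:negative}]
\textbf{Step 1.} \emph{The limit set.} We construct finite families $\mathcal P_j$ of disjoint sheets with weights $w_P$ of total sum $1$. The family $\mathcal P_0$ consists of $[0,1]^2\times\{0\}$. Each $P\in\mathcal P_j$ will carry a history $(r_1,\dots,r_j)$ and have the corresponding slope $s_j$.

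Let $\Delta_j$ be the least distance between distinct sheets of $\mathcal P_j$, with $\Delta_0\coloneqq\infty$. Put $\eta_0\coloneqq1$ and $\eta_{j+1}\coloneqq\min\{\eta_j/2,\Delta_j/20\}$. To obtain $\mathcal P_{j+1}$, apply Lemma \ref{lem:split} to every $P\in\mathcal P_j$ with $d=d_{j+1}$ and $\eta=\eta_{j+1}$, and multiply the new weights by $w_P$. The new sheets are disjoint. Every history of length $j$ has total weight $2^{-j}$, and
\begin{equation}\label{eq:sep}
\sum_{l>j}\eta_l\le\Delta_j/10.
\end{equation}

The closure $\tilde K$ of the union of all the sheets is compact. Let $K\subseteq\tilde K$ be the compact set of limits of points whose generations tend to infinity. By \eqref{eq:sep}, every $y\in K$ determines a chain of sheets $P_j(y)\in\mathcal P_j$, each a child of the previous one. Let $p_j(y)\in P_j(y)$ be the point with the same coordinates $(t_1,t_2)$ as $y$. Then
\begin{equation}\label{eq:chain}
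p_j(y)=p_{j-1}(y)+h_j(y)d_j,\qquad0\le h_j\le\eta_j,\qquad\|y-p_j(y)\|\le\Delta_j/10.
\end{equation}
For $P\in\mathcal P_j$, the sets $K_P\coloneqq\{y\in K\mid P_j(y)=P\}$ are closed and mutually separated.

Let $\mu$ be a weak limit point of $\sum_{P\in\mathcal P_j}w_P\lambda_P$. It is a probability measure on $K$ with $\mu(K_P)=w_P$. So the signs $r_j$ are independent and fair under $\mu$. The function $s\coloneqq\lim_js_j$ is continuous on $K$. From now on, $X_2\coloneqq(0,1,s)$.

\smallskip\noindent
\textbf{Step 2.} \emph{The derivations.} By Lemma \ref{lem:split} c), the functionals $\sum_{P\in\mathcal P_j}w_P{\sf L}^i_P$ converge in $\|\cdot\|_*$. On cylindrical functions their limit is $\int\d u(X_i)\,\d\mu$. This functional is thus a $\|\cdot\|_*$-limit of finitely supported measures on $\tilde K$ of total mass zero. Choose a rapidly converging sequence of such measures, and apply Kantorovich--Rubinstein duality to its first term and its increments. This gives $m^i_l\ge0$ and $y^i_l,\bar y^i_l\in\tilde K$ with
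\[
\int\d u(X_i)\,\d\mu=\sum_lm^i_l\big(u(y^i_l)-u(\bar y^i_l)\big),\qquad\sum_lm^i_l\|y^i_l-\bar y^i_l\|<\infty.
\]
The linear span of $\tilde K$ is $\sigma$-compact, so by Baire's theorem there is a unit vector $e$ outside it. Join $y^i_l$ to $\bar y^i_l$ by the broken line through $y^i_l+\|y^i_l-\bar y^i_l\|e$. Let $\lambda^i_l$ be its length measure and ${\sf t}^i_l$ its unit tangent. Then $\lambda^i_l(K)=0$. Define $\mm$ and $v_i$ by
\[
\mm\coloneqq\mu+\sum_{i,l}m^i_l\lambda^i_l,\qquad v_i\,\mm\coloneqq X_i\,\mu+\sum_lm^i_l\,{\sf t}^i_l\,\lambda^i_l.
\]
The measure $\mm$ is finite, has compact support, and restricts to $\mu$ on $K$. The fields $v_i$ are bounded, equal $X_i$ on $K$, and satisfy $\int\d u(v_i)\,\d\mm=0$ for every cylindrical $u$. By Lemma \ref{lem:fields}, they induce divergence-free derivations $b_1,b_2\in\mathscr X(\mm)$.

\smallskip\noindent
\textbf{Step 3.} \emph{The test functions.} Fix $n$. All sums in this step are over $N_{n-1}<j\le N_n$. Define a real martingale by $\alpha_{N_{n-1}}\coloneqq0$ and
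\[
\alpha_j\coloneqq\alpha_{j-1}+r_ja_j,\qquad a_j\coloneqq\|d_j\|\,\1_{\{|\alpha_{j-1}|<1\}}.
\]
Then $|\alpha_j|\le2$ and $\E\alpha_{N_n}^2=\E\sum a_j^2$. On the event $\{\sum\|d_j\|^2>1\}$ we have $\alpha_{N_n}^2+\sum a_j^2\ge1$. Therefore
\begin{equation}\label{eq:quarter}
\int\alpha_{N_n}^2\,\d\mu\ge\frac14.
\end{equation}
For $y=(t_1,t_2,z)\in K$, set
\[
f^n(y)\coloneqq\sum a_j\,\vartheta_{P_{j-1}(y)}(t_1),\qquad g^n(y)\coloneqq\sum a_j\,h_j(y).
\]
Both functions take values in $[0,\sum\eta_j]$, so they tend to $0$ uniformly. Let $f_j,g_j$ be their partial sums up to the index $j$. On each $K_P$ with $P\in\mathcal P_j$, we have $h_j=r_jt_2+{\rm const}$ by Lemma \ref{lem:split} a). By induction,
\begin{equation}\label{eq:affine}
f_j=\alpha_jt_1+{\rm const},\qquad g_j=\alpha_jt_2+{\rm const}\qquad\text{on }K_P.
\end{equation}

We claim that $f^n$ and $g^n$ are $4$-Lipschitz on $K$. Let $y,y'\in K$. If $P_{N_n}(y)=P_{N_n}(y')$, use \eqref{eq:affine}. Otherwise, let $j\le N_n$ be the first index with $P_j(y)\ne P_j(y')$. By \eqref{eq:chain}, we have $\|y-y'\|\ge\frac45\Delta_j$. If $j\le N_{n-1}$, the claim follows from \eqref{eq:sep}.

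If $j>N_{n-1}$, put $\varrho\coloneqq\|p_j(y)-p_j(y')\|\le\|y-y'\|+\Delta_j/5$. The two sheets have the same parent, whose slope has norm at most $1$. Hence $\|d_j\|\,|h_j(y)-h_j(y')|\le\varrho$, and
\[
|g_j(y)-g_j(y')|\le|\alpha_{j-1}|\,|t_2-t_2'|+a_j|h_j(y)-h_j(y')|\le3\varrho.
\]
The same bound holds for $f_j$, because $\vartheta_P$ is $1$-Lipschitz. By \eqref{eq:sep}, the remaining terms contribute at most $\Delta_j/5$. The total is at most $3\|y-y'\|+\frac45\Delta_j\le4\|y-y'\|$, as claimed.

Extend $f^n$ and $g^n$ to $\B$ with the same Lipschitz constants and supremum norms. By strong locality and \eqref{eq:affine}, we have $b_1(f^n)=b_2(g^n)=\alpha_{N_n}$ and $b_2(f^n)=b_1(g^n)=0$ almost everywhere on $K$. The statement now follows from \eqref{eq:quarter}.
\end{proof}

\subsection{Bibliographical notes}
\begin{itemize}
\item Lemma \ref{lem:block} is a form of Pisier's renorming theorem \cite{Pis}. We included a proof for the reader's convenience.
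\item The earlier example of a discontinuous product is that of Williams \cite{Wil}. The example of \cite{ABMT} separates a different pair of notions: it is a metric current that is not a flat chain.
\end{itemize}

\subsection{List of symbols}
\begin{tabular}{p{2.4cm}p{11.4cm}}
$\lambda_P$, ${\sf L}^i_P$ & uniform measure and boundary functionals of a sheet $P$\\
$\mathcal P_j$, $\Delta_j$ & sheets of generation $j$ and their separation
\end{tabular}

\section{Equivalence of the three conditions}\label{sec:equiv}
\subsection{Proof of the equivalence}
\begin{theorem}[Weak continuity of Jacobians]\label{thm:positive}
Let $(\X,\sfd,\mm)$ be a metric measure space. Suppose that $\mm$-almost all of $\X$ is covered by countably many Borel sets, each of which embeds bi-Lipschitzly into some $2$-uniformly convex Banach space. Then \eqref{eq:WC} holds for every $k\ge1$ and all $b_1,\dots,b_k\in\mathscr X(\mm)$.
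\end{theorem}
\begin{proof}
\textbf{Step 1.} \emph{Reductions.} By multilinearity and Laplace expansion, the difference of the two determinants in \eqref{eq:WC} is a finite sum of minors of $(b_i(f_j^n-f_j))$, with fixed coefficients in $L^\infty(\mm)$. Since $k$ is arbitrary, we may assume that $f_j=0$. The determinants are uniformly bounded. It therefore suffices to show that their integrals tend to $0$ on every compact set $K$ contained in one of the given Borel sets.

Identify $K$ with a subset of a separable $c$-convex space $\B$, which is reflexive. A Lipschitz function on $K$ extends to $\X$ and to $\B$ with the same supremum norm and a controlled Lipschitz constant. By strong locality, the value of $b_i$ on $K$ does not depend on the extension. Hence the $b_i$ induce Weaver derivations on $(\B,\mm|_K)$.

We may thus assume that $\X=\B$, that $\mm$ is a compactly supported probability measure, and that the $f^n_j$ are $1$-Lipschitz and tend to $0$ uniformly. By Lemma \ref{lem:fields} ii), each $b_i$ is given by a bounded field $v_i$. We normalise so that $\|v_i\|\le1$.

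\smallskip\noindent
\textbf{Step 2.} \emph{Freezing the fields.} Fix $\delta\in(0,1)$. Choose finitely many disjoint Borel sets $A$ of positive measure, covering all but a set of measure $\delta$, and vectors $v_i^A$ in the unit ball with $\|v_i-v_i^A\|\le\delta$ on $A$. Let $\nu_A\coloneqq\mm|_A/\mm(A)$. By the continuity of the $b_i$, there is $r>0$ such that
\[
\Big|\int b_i(u)\,\d\nu_A\Big|\le\delta\quad\text{for all $i$ and $A$, whenever $\Lip(u)\le1$ and }|u|\le r.
\]
Let $u_1,\dots,u_k$ be cylindrical, $1$-Lipschitz and bounded by $r$. They factor through a common finite-dimensional quotient ${\sf q}\colon\B\to V$, and $V$ is $c$-convex. In the directions ${\sf q}v_i^A$, the measure ${\sf q}_\#\nu_A$ has invariance defect at most $2\delta$. Apply Theorem \ref{thm:jac}, replace $v_i^A$ with $v_i$, and sum over $A$. We get
\[
\Big|\int\det\big(b_i(u_j)\big)\,\d\mm\Big|\le C\big(\delta^{2^{1-k}}+\delta\big),
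\]
where $C$ depends only on $c$ and $k$.

The left-hand side is continuous in each $u_j$ separately. Approximating one argument at a time, we extend the inequality to all $1$-Lipschitz functions bounded by $r$. In particular, it holds for $f^n_1,\dots,f^n_k$ when $n$ is large. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The implication i)$\Rightarrow$ii) follows from Theorem \ref{thm:positive}, and ii)$\Rightarrow$iii) is immediate. If i) fails, Theorem \ref{thm:negative} provides divergence-free derivations that violate \eqref{eq:WC}, so iii) fails.
\end{proof}

\subsection{Metric currents in Hilbert spaces}
Let $\mm$ be a finite Borel measure on a separable Hilbert space $\HH$. The tangent fields form a closed $L^\infty(\mm)$-submodule of the separable space $L^1(\mm;\HH)$. Apply the Gram--Schmidt procedure pointwise to a dense sequence in this submodule. We obtain tangent fields $(e_l)_l$ whose non-zero values at $y$ form an orthonormal basis of a closed subspace $V_\mm(y)\subseteq\HH$. The tangent fields are exactly the integrable sections of $V_\mm$. We denote by $\Lambda^k\HH$ the Hilbertian exterior power.

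\begin{corollary}\label{cor:Hilbert}
Let $\tau\in L^1(\mm;\Lambda^k\HH)$. Then the following conditions are equivalent:
\begin{itemize}
\item[\rm i)] There is a metric $k$-current $T$ such that
\[
T(h,u_1,\dots,u_k)=\int h\,\langle\tau,\d u_1\wedge\dots\wedge\d u_k\rangle\,\d\mm
\]
for all $h\in\LIP_b(\HH)$ and all cylindrical $u_1,\dots,u_k$.
\item[\rm ii)] $\tau(y)\in\Lambda^kV_\mm(y)$ for $\mm$-a.e.\ $y$.
\end{itemize}
\end{corollary}
\begin{proof}
Assume i). By the continuity of $T$ in $u_1$, the contraction of $\tau$ with any $k-1$ constant covectors is a tangent field. Let the covectors range over a countable dense set. Then, for a.e.\ $y$, all contractions of $\tau(y)$ lie in $V_\mm(y)$. This is ii).

Assume ii). Let $\tau^N$ be the pointwise orthogonal projection of $\tau$ onto the $k$-th exterior power of the span of $e_1,\dots,e_N$. Then $\tau^N\to\tau$ in $L^1$. Each $\tau^N$ is a finite sum of products $e_{l_1}\wedge\dots\wedge e_{l_k}$ with integrable coefficients. By Lemma \ref{lem:fields} i) and Theorem \ref{thm:positive}, it defines a metric current $T^N$. The estimate
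\[
|(T^N-T^{N'})(h,f_1,\dots,f_k)|\le\prod_j\Lip(f_j)\int|h|\,|\tau^N-\tau^{N'}|\,\d\mm
\]
holds for cylindrical $f_j$, hence for all Lipschitz $f_j$ by continuity. So $(T^N)_N$ is a Cauchy sequence in mass, and its limit is the required current.
\end{proof}

The corollary concerns currents given by an integrable $k$-vector field. We do not assert that every metric current in an infinite-dimensional Hilbert space is of this form.

\subsection{Bibliographical notes}
\begin{itemize}
\item In $\R^d$, the bundle $V_\mm$ is the decomposability bundle of Alberti and Marchese \cite{AM}. This identification, and the implication i)$\Rightarrow$ii) of Corollary \ref{cor:Hilbert} in $\R^d$, are contained in \cite{ABM}.
\end{itemize}

\end{document}
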